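\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{On Finding Patterns of Primes with a Quantum Computer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Green and Tao \cite{GT08} proved that the primes contain arithmetic progressions of every length. Maynard \cite{May15} and Tao, following Zhang \cite{Zha14}, proved that they contain clusters of every size. These proofs do not say how to find the patterns. Among $n$-bit integers, the known searches, classical or quantum, take time $n^{\Omega(k)}$ to produce a pattern of $k$ primes. To our knowledge it has remained open whether $k$ can be removed from the exponent.

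Here we remove it on a quantum computer, with no unproved hypothesis. We find a $k$-term progression of $n$-bit primes in time $f(k)\cdot\poly(n)$. We also find $m$ primes of this size in an interval of length $e^{O(m)}$ in time $\poly(n)$, for every $m$ up to a constant times $\log n$.

Behind both algorithms is a constructive form of the sieve. Given at most $k$ forbidden residue classes modulo each prime up to $z$, we find in quantum polynomial time an integer that avoids them all, in any interval of length $z^{2k+O(\sqrt{k\log k})}$.

Three points help to measure these results:
\begin{enumerate}
\item To leading order, the exponent $2k$ is the best one at which sieve methods are known to give even the existence of such an integer.
\item When the residue classes are given by an oracle, we prove that classical algorithms need exponentially many queries.
\item The algorithms for primes use no oracle, and their output can be checked classically. For clusters of $\Theta(\log n)$ primes they replace time $n^{\Omega(\log n)}$ by polynomial time.
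\end{enumerate}
\end{abstract}

\section{Introduction}

Finding a large prime is easy: choose $n$-bit integers at random and test each one \cite{AKS04}. About $n$ trials suffice. Finding several large primes in a prescribed pattern is much harder, although we now know that many such patterns occur.

Green and Tao \cite{GT08} showed that there are $k$-term arithmetic progressions of primes for every $k$. After Zhang's theorem on bounded gaps \cite{Zha14}, Maynard \cite{May15} and, independently, Tao showed that infinitely many intervals of length $e^{O(m)}$ contain $m$ primes. Maynard \cite{May16} then allowed $m$ to be as large as a constant times $\log n$, where $n$ is the length of the primes. How long does it take to produce one of these patterns? Must every additional prime cost another power of $n$?

In the known algorithms it does. The standard method is the \emph{wheel}. One fixes a good residue class modulo the product of the primes up to about $n$, and then tries members of the class. Heuristically each entry of the pattern is now prime with probability about $(\log n)/n$, so a prime $k$-tuple costs about $(n/\log n)^k$ trials. Sorenson and Webster \cite{SW20} analyze the wheel as a way of listing all tuples up to a bound, and under the Hardy--Littlewood conjecture this is their cost per tuple. For progressions and clusters there is more freedom, but the exponent is still linear in the number of primes. Latorre and Sierra \cite{LS14} prepare superpositions of primes and twin primes by rejection and by Grover search, which can only halve the exponent.

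The same obstacle appears in sieve theory itself. Forbid $k$ residue classes modulo each prime up to $z$. Selberg's sieve shows that some integer survives in every interval of length about $z^{2k}$ \cite{Sel91}, even when the survivors have density exponentially small in $k$. The situation resembles that of the Lov\'asz Local Lemma before its algorithmic versions (see \cite{MT10}). The proof supplies a weight that is concentrated on the good integers. But the weight is the square of a long signed sum, and no efficient way to sample from it was known.

We show that a quantum computer can sample from such weights, by making the signed sum an amplitude. This makes Selberg's sieve constructive, and gives algorithmic forms of the Green--Tao and Maynard--Tao theorems whose exponent does not depend on the size of the pattern.

Our circuit follows a known template. One builds a superposition of frequencies through an efficiently invertible injection, and then applies a Fourier transform. Fefferman and Umans \cite{FU16} use this to sample in proportion to the squared values of polynomials such as the Permanent. When the inverse map is a decoder, it is the reduction of Aharonov and Ta-Shma \cite{AT03} and Regev \cite{Reg09}. That reduction underlies the algorithms of Chen, Liu and Zhandry \cite{CLZ22} and of Yamakawa and Zhandry \cite{YZ24}, and Decoded Quantum Interferometry \cite{JSW25}. Our sampler can be viewed as its counterpart for Chinese remainder codes \cite{GRS00}. From number theory we take the link between Selberg's weights and the large sieve, which goes back to Kobayashi \cite{Kob73}, and the shape of Maynard's weights \cite{May15,May16}. We claim no new existence theorem about primes.

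Recently, Kramer et al.\ \cite{KGJ26} proved an oracle separation for Decoded Quantum Interferometry on folded Reed--Solomon codes, and Mazumder and Niroula \cite{MN26} looked for further problems to which it applies. Their problems are built from codes over finite fields. We know of no earlier use of these methods for sieves or for finding primes.

\section{Overview}
\subsection{Our Goals}

Throughout, $X$ is a large integer and $n=\log X$, so the integers in $(X,2X]$ have $\Theta(n)$ bits. Logarithms are natural, $p$ denotes a prime, and $e(t)=e^{2\pi i t}$. The degree of every polynomial written $\poly(\cdot)$ is an absolute constant.

We would like to find patterns of primes in $(X,2X]$ in time $\poly(n)$. A sieve weight has the form $|A(N)|^2$, where $A(N)$ is a linear combination of the functions $e(aN/q)$ with $q\leq\sqrt X$. Patterns that are very rare under the uniform distribution are common under a well-chosen weight. So we have two tasks. The first is to pass from the coefficient vector of $A$ to a sample from $|A|^2$. The second is to prepare that vector, which involves exponentially many primes, at a cost polynomial in both $n$ and $k$.

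\subsection{Our Results}

Section \ref{sec-sampler} carries out the first task for every such $A$. In Section \ref{sec-sieve} we carry out the second for Selberg's weights, and obtain the constructive sieve (Theorem \ref{thm-sieve}). It returns a nearly uniform survivor in time $\poly(k,n)$ whenever $X\geq z^{2k+O(\sqrt{k\log k})}$. Section \ref{sec-classical} shows that a classical algorithm needs about $(n/(Ck^2\log n))^k$ queries for the same problem (Corollary \ref{cor-classical}). For fixed $k$ this matches the wheel, and for suitable growing $k$ it is $2^{\Omega(\sqrt{n/\log n})}$.

We then turn to the primes. In Section \ref{sec-ap} we find a $k$-term progression of primes with $O_k(1)$ expected runs of a polynomial-time quantum algorithm (Theorem \ref{thm-ap}). In Sections \ref{sec-weights} and \ref{sec-clusters} we sample from weights of Maynard--Tao type. For an admissible tuple $h_1,\dots,h_k\in[0,k^3]$ with $k\leq n^{1/5}$, this finds in time $\poly(n)$ an $N$ for which $\Omega(\log k)$ of the numbers $N+h_i$ are prime (Theorem \ref{thm-clusters}).

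We do not prove that the problems about primes are classically hard. That would separate $\mathbf{P}$ from $\mathbf{NP}$, and we leave it as a conjecture in Section \ref{sec-summary}.

\section{Quantum Preliminaries}

We use the quantum circuit model and four standard subroutines, each of which may be controlled by other registers. They are preparation of the uniform superposition on $\Z_q$, the Quantum Fourier Transform over $\Z_q$ \cite{Kit95}, rotation of a qubit through an efficiently computable angle, and factoring without garbage \cite{Sho97,BBBV97}. Each can be implemented with error $2^{-b}$ in time polynomial in $b$ and its input length. Real parameters can be computed to the same accuracy. We take $b$ to be a large polynomial and neglect these errors.

For a finite set $S$, we write $\ket S$ for the uniform superposition on $S$. A procedure \emph{prepares} a vector $v$ with $\|v\|\leq1$ if it reports success with probability $\|v\|^2$ and then holds $v/\|v\|$. For example, by rotating and measuring an extra qubit we can multiply the amplitude of each basis state by an efficiently computable number in $[0,1]$. We call this \emph{damping}. When a procedure does not succeed it outputs $\bot$, and output probabilities are not conditioned on success unless we say so.

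The last tool is Bennett's uncomputation, as used in \cite[Lemma 1]{FU16}. It is stated there for uniform amplitudes, and the same circuit works in general.

\begin{lemma}\label{lem-inject}
Suppose $h$ is injective on a set $S$, and that $h$ and its inverse can be computed in polynomial time with a factoring subroutine. Then we can efficiently transform $\sum_{x\in S}\alpha_x\ket x$ into $\sum_{x\in S}\alpha_x\ket{h(x)}$.
\end{lemma}
\begin{proof}
Write $h(x)$ in a new register, and clear the old one by computing $h^{-1}$ from the new one.
\end{proof}

\section{Trigonometric Polynomial Sampling on a Quantum Computer}\label{sec-sampler}

This section gives the sampler that all our algorithms use.

\begin{definition}[Level $R$]
Let $\mathcal F_R$ be the set of reduced fractions in $[0,1)$ with denominator at most $R$. A function $A:\Z\to\mathbb C$ has \emph{level $R$} if
$$A(N)=\sum_{\theta\in\mathcal F_R}\alpha_\theta\, e(\theta N).$$
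Its \emph{coefficient vector} is $\ket{\hat A}=\sum_\theta\alpha_\theta\ket\theta$. We write $\|A\|^2=\sum_\theta|\alpha_\theta|^2$, which is the mean of $|A|^2$ over a period.
\end{definition}

Suppose $W$ is coprime to every denominator that occurs in $A$. Then the \emph{restriction} $N\mapsto A(Y+WN)$ has level $R$ and the same norm. Its coefficient vector is obtained efficiently by $\ket\theta\mapsto e(\theta Y)\ket{W\theta\bmod1}$. Thus what we prove for intervals also holds for progressions with difference $W$.

Distinct elements of $\mathcal F_R$ are at least $R^{-2}$ apart modulo $1$. So Theorem 1 of Montgomery and Vaughan \cite{MV74}, applied to the off-diagonal terms, gives the large sieve in the following two-sided form.

\begin{theorem}[Large sieve]\label{thm-ls}
If $A$ has level $R$ and $I$ is a set of $X$ consecutive integers, then
$$(X-R^2)\|A\|^2\leq\sum_{N\in I}|A(N)|^2\leq(X+R^2)\|A\|^2.$$
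\end{theorem}

From now on $I$ denotes a set of $X$ consecutive integers, each with $\poly(n)$ bits.

\begin{theorem}[Interval Sampling Theorem]\label{thm-sample}
Let $A$ have level $R$, with $R^2\leq X$. If we can prepare $\ket{\hat A}$, then with $\poly(n)$ further gates we can output each $N\in I$ with probability
$$\frac{|A(N)|^2}{5X},$$
and $\bot$ otherwise.
\end{theorem}
\begin{proof}
After a translation, $I=\{0,\dots,X-1\}$. Let $J=2^bX$, where $b$ is our precision parameter, and let $M=2XJ$. Put $K(N)=\sum_{j=0}^{J-1}e(jN/M)$.
\begin{enumerate}
\item Prepare $\ket{\hat A}\otimes J^{-1/2}\sum_{j=0}^{J-1}\ket j$.
\item Apply Lemma \ref{lem-inject} to the map $(\theta,j)\mapsto y=\lceil M\theta\rceil+j$.
\item Apply the Quantum Fourier Transform over $\Z_M$ and measure, obtaining $N$.
\item If $N\in I$, output it with probability $MJ/(5X|K(N)|^2)$.
\end{enumerate}
In Step 2 we have $0\leq y/M-\theta<1/(2X)\leq1/(2R^2)$. Hence $y<M$, and $\theta$ is the only element of $\mathcal F_R$ this close to $y/M$. It is a convergent of the continued fraction of $y/M$, so the map is efficiently invertible.

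In Step 3 the amplitude of $N$ is
$$\frac{K(N)}{\sqrt{MJ}}\sum_\theta\alpha_\theta\, e\!\left(\frac{\lceil M\theta\rceil N}{M}\right).$$
For $N\in I$ the sum differs from $A(N)$ by at most $(2\pi X/M)\sum_\theta|\alpha_\theta|\leq\pi R/J$, which is negligible. For $0<N<X$ we have $\pi JN/M\leq\pi/2$, and so
$$|K(N)|=\frac{\sin(\pi JN/M)}{\sin(\pi N/M)}\geq\frac{2J}{\pi}.$$
Also $K(0)=J$. The quantity in Step 4 is therefore at most $\pi^2/10<1$, and $N$ is output with the stated probability.
\end{proof}

Our functions $A$ will be sums of products of local factors. For $u:\Z_p\to\mathbb C$ write $\ket u=p^{-1/2}\sum_xu(x)\ket x$.

\begin{lemma}\label{lem-assemble}
There is an efficient unitary with the following property. If $q=p_1\cdots p_t$ with $p_1<\dots<p_t$, and each $u_i:\Z_{p_i}\to\mathbb C$ has mean zero, then it maps $\ket q\ket{u_1}\cdots\ket{u_t}$ to the coefficient vector of $N\mapsto\prod_iu_i(N\bmod p_i)$. Every frequency of this product has denominator exactly $q$.
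\end{lemma}
\begin{proof}
Apply the inverse Fourier transform to each $\ket{u_i}$. This gives the Fourier coefficients of $u_i$, which are supported on residues $a_i\neq0$. Then $\sum_ia_i/p_i\bmod1$ has denominator exactly $q$, and it determines the $a_i$ by the Chinese remainder theorem. Apply Lemma \ref{lem-inject} to $(q,a_1,\dots,a_t)\mapsto\sum_ia_i/p_i\bmod1$.
\end{proof}

\section{Sampling from the Sifted Set}\label{sec-sieve}

We now prepare the coefficient vector of Selberg's weight.

\begin{definition}[Sieve instance]
A \emph{$(k,z)$-instance}, for $k\geq1$ and $2\leq z\leq X$, consists of a set $\Omega_p\subsetneq\Z_p$ with $|\Omega_p|\leq k$ for each prime $p\leq z$. It is given by a subroutine that lists $\Omega_p$ on input $p$. An integer $N$ is \emph{sifted} if $N\bmod p\notin\Omega_p$ for all $p\leq z$.
\end{definition}

We ignore primes with $\Omega_p=\emptyset$. For the others, put
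$$g_p=\frac{|\Omega_p|}{p},\qquad\gamma_p=\frac{g_p}{1-g_p},\qquad
u_p(x)=\begin{cases}\gamma_p^{1/2}&x\notin\Omega_p,\\-\gamma_p^{-1/2}&x\in\Omega_p.\end{cases}$$
The function $u_p$ has mean $0$ and mean square $1$. For a squarefree product $q$ of these primes let $\gamma_q=\prod_{p|q}\gamma_p$ and $u_q=\prod_{p|q}u_p$. The $u_q$ are orthonormal.

Let $\bq$ be the random squarefree integer that contains each $p$ independently with probability $g_p$. Then $\Pr[\bq=q]=V\gamma_q$, where $V=\prod_{p\leq z}(1-g_p)$. Since $\sum_{p\leq z}(\log p)/p\leq\log z$ \cite{RS62}, we have
\begin{equation}\label{eq-mean}
\E[\log\bq]\leq k\log z.
\end{equation}

\begin{definition}[Selberg amplitude]
We define $A_R=\sum_{q\leq R}\sqrt{V\gamma_q}\,u_q$ and $G_R=\Pr[\bq\leq R]$.
\end{definition}

This function has level $R$, and
\begin{equation}\label{eq-value}
\|A_R\|^2=G_R,\qquad A_R(N)=\sqrt V\sum_{q\leq R}\gamma_q=\frac{G_R}{\sqrt V}\quad\text{for every sifted }N.
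\end{equation}

\begin{theorem}[Selberg Sampling Theorem]\label{thm-selberg}
Let $R^2\leq X$ and $0<\epsilon<1$. Consider the distribution on $I\cup\{\bot\}$ that gives each $N\in I$ probability $A_R(N)^2/(5X)$. A quantum computer can sample from it within total variation distance $\epsilon$ in time $\poly(k,n,1/\epsilon)$.
\end{theorem}
\begin{proof}
We first approximate the unit vector $\ket\Psi=\sum_q\sqrt{V\gamma_q}\ket q$. Let $D=\lceil2k^2(\log_2z+1)/\epsilon^2\rceil$. Partition the integers into blocks. Each integer in $[2,D]$ is an \emph{initial} block, and each range $(2^iD,2^{i+1}D]$ is cut into $D$ \emph{later} blocks of length $2^i$.

At most $D(\log_2z+1)$ later blocks meet $[2,z]$, and each has $\sum g_p\leq k/D$. So the probability that some block contains two prime factors of $\bq$ is at most $k^2(\log_2z+1)/D\leq\epsilon^2/2$. Let $\ket{\Psi'}$ be obtained from $\ket\Psi$ by deleting these $q$ and renormalizing. Then $\|\Psi-\Psi'\|^2\leq2-2\sqrt{1-\epsilon^2/2}\leq\epsilon^2$.

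The algorithm is as follows.
\begin{enumerate}
\item For each block meeting $[2,z]$, construct the unit vector proportional to $\ket1+\sum_p\sqrt{\gamma_p}\ket p$, where $p\leq z$ runs over the block.
\item Replace the contents of these registers by their product, using Lemma \ref{lem-inject}. This gives $\ket{\Psi'}$.
\item Output $\bot$ unless $q\leq R$.
\item For each $p|q$, append the unit vector $\ket{u_p}=\sqrt{g_p}\,\ket{\Z_p\setminus\Omega_p}-\sqrt{1-g_p}\,\ket{\Omega_p}$.
\item Apply Lemma \ref{lem-assemble}, and then Theorem \ref{thm-sample}.
\end{enumerate}
For an initial block, Step 1 is a single rotation. In a later block $S$ of length $\ell$ we have $g_p\leq k/(\ell D)\leq1/(2\ell)$, so $\gamma_p\leq1/\ell$. Start from $(\ket1+\ket S)/\sqrt2$. Damp each prime $p\leq z$ in $S$ by $\sqrt{\ell\gamma_p}$, and every other element of $S$ by $0$. This succeeds with probability at least $1/2$. We repeat it separately for each block until it succeeds, and polynomially many repetitions leave a negligible chance of failure.

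Step 4 is efficient by Lemma \ref{lem-inject}, because the sorted list $\Omega_p$ lets us index the elements of $\Omega_p$ and of its complement.

If Step 2 produced $\ket\Psi$, we would prepare exactly $\ket{\hat A_R}$. Using $\ket{\Psi'}$ instead changes the output distribution by at most $\epsilon$.
\end{proof}

\begin{corollary}\label{cor-point}
Let $z=X^{1/(4k)}$ and $R=X^{1/2}$. The distribution in Theorem \ref{thm-selberg} gives each sifted $N\in I$ probability at least $1/(20VX)$.
\end{corollary}
\begin{proof}
By \eqref{eq-mean} and Markov's inequality, $G_R\geq1/2$. Now use \eqref{eq-value}.
\end{proof}

Next we show that almost all of the weight lies on sifted integers. We bound the rest one prime at a time, as in Selberg's $\Lambda^2\Lambda^-$ sieve \cite{Sel91}.

\begin{theorem}[Constructive sieve]\label{thm-sieve}
For $0<\epsilon<1/2$, put
$$\tau=\log(24k/\epsilon),\qquad\beta(k,\epsilon)=2k+2\sqrt{2k\tau}+2\tau+5.$$
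If $X\geq z^{\beta(k,\epsilon)}$, then for every $(k,z)$-instance the interval $I$ contains a sifted integer. Moreover, a quantum computer can sample within total variation distance $\epsilon$ from the uniform distribution on the sifted integers of $I$, in expected time $\poly(k,n,1/\epsilon)$.
\end{theorem}
\begin{proof}
Let $t=\sqrt{2k\tau}+\tau$. By \eqref{eq-mean}, $\log\bq/\log z$ is a sum of independent $[0,1]$-valued variables with total mean at most $k$. The Chernoff bound gives
\begin{equation}\label{eq-tail}
\Pr[\bq>z^{k+t}]\leq e^{-t^2/(2k+t)}\leq e^{-\tau}.
\end{equation}
A \emph{trial} chooses $U$ uniformly in $[0,1]$ and runs Theorem \ref{thm-selberg} with $R=z^{k+t+1+U}$. Note that $zR^2\leq X$. We first analyze a trial without sampling error.

By \eqref{eq-value}, all sifted $N\in I$ are equally likely. By Theorem \ref{thm-ls} and \eqref{eq-tail}, the trial outputs an integer with probability at least $(X-R^2)G_R/(5X)\geq1/20$.

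Fix $p$ and $x\in\Omega_p$, and let $N\equiv x\pmod p$. Since $\sqrt{\gamma_p}\,u_p(x)=-1$, the terms $q$ and $pq$ of $A_R(N)$ cancel whenever both are present. What remains is
$$A_R(N)=\sum_{p\nmid q,\ R/p<q\leq R}\sqrt{V\gamma_q}\,u_q(N).$$
The right side has level $R$, denominators coprime to $p$, and squared norm at most $\Pr[R/p<\bq\leq R]$. Apply Theorem \ref{thm-ls} to its restriction to the class of $x$. Since $X/p+1+R^2\leq3X/p$, we get
$$\sum_{N\in I,\ N\equiv x\ (\mathrm{mod}\ p)}A_R(N)^2\leq\frac{3X}{p}\Pr[R/p<\bq\leq R].$$
For fixed $q$, the event $R/p<q\leq R$ requires $q>z^{k+t}$, and its probability over $U$ is at most $\log p/\log z$. Sum over $x$ and $p$, and average over $U$. The probability of outputting an integer that is not sifted is at most
$$\frac35\sum_{p\leq z}g_p\frac{\log p}{\log z}\,e^{-\tau}\leq\frac35ke^{-\tau}=\frac{\epsilon}{40}.$$
So, conditioned on not being $\bot$, the output is sifted with probability at least $1-\epsilon/2$. In particular sifted integers exist, and the conditional distribution is within $\epsilon/2$ of uniform on them.

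Finally, run trials with sampling error $\epsilon/80$ until one outputs an integer. This takes $O(1)$ trials in expectation, and changes the conditional distribution by at most $2\cdot20\cdot\epsilon/80=\epsilon/2$.
\end{proof}

\section{Classical Hardness of Finding a Sifted Integer}\label{sec-classical}

Theorem \ref{thm-sieve} treats the sets $\Omega_p$ as a black box. We show that no efficient classical algorithm can do the same, even with an extra oracle that plays the part of factoring. Here $I=\{1,\dots,X\}$.

\begin{definition}[Random instance]\label{def-random}
In a \emph{random $(k,z)$-instance}, $\Omega_p$ is empty for $p\leq k$, and is an independent uniform $k$-subset of $\Z_p$ for $k<p\leq z$. A \emph{prime query} $p$ returns $\Omega_p$. An \emph{integer query} $N\in I$ returns all $p\leq z$ with $N\bmod p\in\Omega_p$.
\end{definition}

\begin{theorem}\label{thm-classical}
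There is an absolute constant $C$ such that, if $z^k\leq X$ and $n\geq2$, a classical algorithm making $T$ queries to a random $(k,z)$-instance outputs a sifted $N\in I$ with probability at most
$$\frac1X+(T+1)\left(\frac{C\log((T+1)n)}{\log z}\right)^k.$$
\end{theorem}
\begin{proof}
We may assume that the algorithm is deterministic and never repeats a query. At the cost of one more query, we may assume that it queries its output.

For fixed $N$, the number of primes returned is a sum of independent indicators with mean at most $\sum_{p\leq z}k/p\leq k\log z\leq n$. It exceeds $4n$ with probability at most $e^{(e-1)n-4n}\leq X^{-2}$. So with probability at least $1-1/X$, no $N\in I$ returns more than $4n$ primes. We halt the algorithm if an answer is longer than this.

Consider an integer query $N$, and condition on all earlier answers. Call $p$ \emph{exposed} if $p\leq k$, or $p$ was an earlier prime query, or $p$ was returned by an earlier integer query, or $p$ divides $N-N'$ for an earlier integer query $N'$. We have $k\leq2n$, and each difference has at most $2n$ prime factors. So at most $8(T+1)n$ primes are exposed.

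The event on which we condition is an intersection of events that each involve a single $\Omega_p$. The sets therefore remain independent. If $p$ is not exposed, $\Omega_p$ is uniform among the $k$-subsets that avoid the residues of the earlier integer queries. The residue of $N$ is not one of these, so it lies in $\Omega_p$ with probability at least $k/p$. Hence $N$ is sifted with probability at most
$$\prod_{\substack{p\leq z\\\text{not exposed}}}\left(1-\frac1p\right)^k\leq\left(\frac1{\log z}\prod_{p\text{ exposed}}\left(1-\frac1p\right)^{-1}\right)^k.$$
Here we used $1-k/p\leq(1-1/p)^k$ and $\prod_{p\leq z}(1-1/p)\leq1/\log z$. The last product is largest when the exposed primes are the smallest ones, and then it is $O(\log((T+1)n))$ by Mertens' theorem. A union bound over the queries completes the proof.
\end{proof}

\begin{corollary}\label{cor-classical}
Let $z=X^{1/\beta(k,1/10)}\geq2$. For an absolute constant $C'$, a classical algorithm that finds a sifted $N\in I$ for a random $(k,z)$-instance with probability at least $1/2$ needs
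$$T+1>\frac14\left(\frac{n}{C'k^2\log n}\right)^k.$$
\end{corollary}
\begin{proof}
Otherwise $\log((T+1)n)\leq2k\log n$. Since $\log z=\Omega(n/k)$, for large enough $C'$ Theorem \ref{thm-classical} bounds the success probability by $1/X+1/4<1/2$.
\end{proof}

Taking $k=\lfloor\sqrt{n/(2C'\log n)}\rfloor$ gives $T=2^{\Omega(\sqrt{n/\log n})}$. For the same parameters, Theorem \ref{thm-sieve} solves every instance in quantum time $\poly(n)$.

\section{Using the Sampler to Find Arithmetic Progressions of Primes}\label{sec-ap}

We need the asymptotic count of progressions. It was proved in \cite{GT10} under two conjectures, which were established in \cite{GT12} and \cite{GTZ12}.

\begin{theorem}[Green, Tao and Ziegler]\label{thm-gtz}
For each $k\geq3$ there is $c_k>0$ such that the number of increasing $k$-term arithmetic progressions of primes in $(X,2X]$ is $(c_k+o(1))X^2/n^k$ as $X\to\infty$.
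\end{theorem}

\begin{theorem}[Algorithmic Green--Tao theorem]\label{thm-ap}
There is a quantum algorithm, running in time $\poly(k,n)$, with the following property. For each $k\geq3$ and all $X\geq X_0(k)$, it outputs an increasing $k$-term arithmetic progression of primes in $(X,2X]$ with probability at least a positive constant depending only on $k$. Hence such a progression can be found in expected time $f(k)\cdot\poly(n)$, for some function $f$.
\end{theorem}
\begin{proof}
Let $z=X^{1/(4k)}$ and $I=(X,2X]$.
\begin{enumerate}
\item Choose $d$ uniformly from $\{1,\dots,X\}$.
\item Set $\Omega_p=\{-jd\bmod p:0\leq j<k\}$. Output $\bot$ if $\Omega_p=\Z_p$ for some $p\leq k$.
\item Sample $N$ by Theorem \ref{thm-selberg}, with $R=X^{1/2}$ and $\epsilon=1/n$.
\item Output $N,N+d,\dots,N+(k-1)d$ if these are all primes in $I$.
\end{enumerate}
Let $P_d$ be the number of $N$ that would pass Step 4. Each such $N$ is sifted. In particular $P_d=0$ if Step 2 rejects $d$.

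For any other $d$, we have $|\Omega_p|=k$ whenever $p>k$ and $p\nmid d$. Write $\sigma_d=(d/\varphi(d))^k$. Since $\prod_{p\leq k}(1-1/p)^{-1}\leq k$,
$$V\leq\prod_{k<p\leq z,\ p\nmid d}\left(1-\frac1p\right)^k\leq\left(\frac{k}{\log z}\right)^k\sigma_d=\frac{(4k^2)^k\sigma_d}{n^k}.$$
Put $b_k=20(4k^2)^k$. By Corollary \ref{cor-point}, the success probability given $d$, without sampling error, is at least
\begin{equation}\label{eq-succ}
\frac{P_d\,n^k}{b_k\sigma_dX}.
\end{equation}
A probability is at most $1$, so $P_d\leq b_k\sigma_dX/n^k$. We also have the standard bound $\sum_{d\leq X}(d/\varphi(d))^{2k}=O_k(X)$. Hence, for a large enough $K$ depending only on $k$,
$$\sum_{d:\,\sigma_d>K}P_d\leq\frac{b_kX}{Kn^k}\sum_{d\leq X}\sigma_d^2\leq\frac{c_k}4\cdot\frac{X^2}{n^k}.$$
By Theorem \ref{thm-gtz}, for large $X$ the $d$ with $\sigma_d\leq K$ account for at least $c_kX^2/(2n^k)$ progressions. Averaging \eqref{eq-succ} over $d$, the algorithm succeeds with probability at least $c_k/(2b_kK)-1/n$.
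\end{proof}

The same sampler finds prime tuples, if they are as plentiful as expected. A tuple of distinct integers $h_1,\dots,h_k$ is \emph{admissible} if $\Omega_p=\{-h_1,\dots,-h_k\}\bmod p$ is a proper subset of $\Z_p$ for every $p$. The Hardy--Littlewood conjecture says that all the $N+h_i$ are prime for $(\mathfrak S+o(1))X/n^k$ values of $N\in(X,2X]$, where $\mathfrak S=\prod_p(1-g_p)(1-1/p)^{-k}$. This corollary is our only conditional result.

\begin{corollary}
If the Hardy--Littlewood conjecture holds for a fixed admissible $k$-tuple, then for large $X$ such an $N$ can be found with $O((4k)^k)$ expected runs of a $\poly(k,n)$-time quantum algorithm.
\end{corollary}
\begin{proof}
With $z=X^{1/(4k)}$ we have $V\leq(\mathfrak S+o(1))(4k/n)^k$. By Corollary \ref{cor-point}, a run with $\epsilon=1/n$ succeeds with probability at least $(4k)^{-k}/20-o(1)$.
\end{proof}

\section{Sampling with Probabilities Proportional to Maynard--Tao Weights}\label{sec-weights}

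We now let the size of the pattern grow with $n$. Our weights have the shape of Maynard's \cite{May15,May16}. We choose the local factors so that they are easy to prepare, and so that every cross term in Section \ref{sec-clusters} is nonnegative.

Let $h_1,\dots,h_k\in[0,k^3]$ be admissible, with $k_0\leq k\leq n^{1/5}$. We use three absolute constants: $\delta<1/10$ is fixed after Theorem \ref{thm-gal}, $C_0$ is fixed in Appendix \ref{app-sums}, and $k_0$ is taken large in terms of both. Since $n\geq k_0^5$, this also makes $X$ large. Put
$$w=k^3,\qquad W_0=\prod_{p\leq w}p,\qquad\rho=\frac{\varphi(W_0)}{W_0},\qquad R=X^\delta,\qquad L=\frac{\log R}{C_0k\log k}.$$
Note that $W_0\leq4^w\leq R$. Let $\mathcal R$ be the set of positive integers $r\leq e^{kL}$ coprime to $W_0$. Every such $r$ is at most $R^{1/2}$. Define
$$\psi(r)=\frac1{L+\log r},\qquad F=\sum_{r\in\mathcal R}\frac{\psi(r)}r,\qquad Z=\sum_{r\in\mathcal R}\frac{\psi(r)^2}r.$$
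These sums normalize two probability distributions on $\mathcal R$,
$$\lambda(r)=\frac{\psi(r)^2}{rZ},\qquad\lambda'(r)=\frac{\psi(r)}{rF}.$$
Appendix \ref{app-sums} contains the routine proof of the following estimates.

\begin{lemma}\label{lem-sums}
We have $\E_{r\sim\lambda}[\log r]\leq(\log R)/(8k)$ and $F^2/Z=\Omega(\rho n(\log k)/k)$.
\end{lemma}

The set $\mathcal R$ is closed under taking divisors, and $\psi$ is decreasing. So under either distribution, $\Pr[d\,|\,r]\leq1/d$ for every $d$.

For $p>w$ the set $\Omega_p=\{-h_1,\dots,-h_k\}\bmod p$ has $k$ elements. For $1\leq j\leq k$ define
$$v_{p,j}(x)=\begin{cases}(p-k)^{-1/2}&x\notin\Omega_p,\\-(p-k)^{1/2}&x=-h_j,\\0&\text{otherwise.}\end{cases}$$
This function has mean zero on $\Z_p$.

\begin{definition}[Maynard--Tao amplitude]
For a tuple $\vec r=(r_1,\dots,r_k)\in\mathcal R^k$, write $q(\vec r)=\prod_jr_j$ and $\lambda(\vec r)=\prod_j\lambda(r_j)$. The tuple is \emph{valid} if $q(\vec r)$ is squarefree and at most $R$. We define
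$$v_{\vec r}=\prod_j\prod_{p|r_j}v_{p,j},\qquad A=\sum_{\vec r\text{ valid}}\sqrt{\lambda(\vec r)}\,v_{\vec r}.$$
\end{definition}

We treat the primes up to $w$ with a wheel, from which we may omit one prime. Let $B$ be $1$ or a prime at most $w$, and put $W=W_0/B$. By admissibility and the Chinese remainder theorem, we can compute $\nu$ such that every $\nu+h_j$ is coprime to $W$. Let
$$I_B=\{N\in(X,2X]:N\equiv\nu\pmod W\},\qquad\text{so that}\quad R^2\leq|I_B|\leq2X/W.$$

\begin{theorem}[Maynard--Tao Sampling Theorem]\label{thm-mt}
In time $\poly(n)$ a quantum computer can output each $N\in I_B$ with probability $A(N)^2/(5|I_B|)$, and $\bot$ otherwise. Moreover, for every set $\mathcal S$ of valid tuples,
\begin{equation}\label{eq-contract}
\Big\|\sum_{\vec r\in\mathcal S}\sqrt{\lambda(\vec r)}\,v_{\vec r}\Big\|^2\leq\sum_{\vec r\in\mathcal S}\lambda(\vec r).
\end{equation}
\end{theorem}
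\begin{proof}
~\begin{enumerate}
\item Construct $k$ copies of the unit vector $\sum_r\sqrt{\lambda(r)}\ket r$.
\item Output $\bot$ unless $\vec r$ is valid.
\item By Lemma \ref{lem-inject}, replace $\ket{\vec r}$ with $\ket{q(\vec r)}\bigotimes_{p|q(\vec r)}\ket{-h_{j(p)}\bmod p}$, where $j(p)$ is the index with $p\,|\,r_{j(p)}$.
\item In the register of each $p$, apply the linear map $\ket{-h_j}\mapsto\ket{v_{p,j}}$.
\item Apply Lemma \ref{lem-assemble}. We have now prepared $\ket{\hat A}$.
\item Apply Theorem \ref{thm-sample} to the restriction of $A$ to $I_B$.
\end{enumerate}

For Step 1, let $\ell=O(n)$ be the number of bits of $\lfloor e^{kL}\rfloor$. Take a uniform superposition over $0\leq i<\ell$, and then over $r\in[2^i,2^{i+1})$. Erase $i$, which is determined by $r$. Damp each $r\in\mathcal R$ by $L\psi(r)\sqrt{2^i/r}\leq1$, and every other $r$ by $0$. The result is proportional to the desired vector. The term $r=1$ alone gives success probability $1/\ell$, so we can make each copy separately by repetition.

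For Step 4, put $g=k/p$. Then
$$\ket{v_{p,j}}=p^{-1/2}\ket{\Z_p\setminus\Omega_p}-\sqrt{1-g}\,\ket{-h_j}.$$
So the map sends $\ket{\Omega_p}$ to the unit vector $\sqrt g\,\ket{\Z_p\setminus\Omega_p}-\sqrt{1-g}\,\ket{\Omega_p}$. It multiplies by $-\sqrt{1-g}$ every vector that is supported on $\Omega_p$ and orthogonal to $\ket{\Omega_p}$. Change basis by Fourier transforms of sizes $k$ and $p-k$ on $\Omega_p$ and its complement. In the new basis the map is a rotation in the plane of two basis vectors, together with a sign change and a damping on $k-1$ others. So it can be implemented efficiently.

Steps 3 to 5 do not increase norms, which gives \eqref{eq-contract}.
\end{proof}

\section{Using These Weights to Find Clusters of Primes}\label{sec-clusters}

We must show that the sampled $N$ has a good chance of giving many primes. The one deep input is Gallagher's prime number theorem \cite{Gal70}. The following is a special case of the version in \cite[Lemma 4.3]{MV75}.

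\begin{theorem}[Gallagher]\label{thm-gal}
There are absolute constants $c_1,C_1>0$ such that the following holds whenever $\exp(\sqrt{\log3X})\leq P\leq X^{c_1}$. Among the primitive Dirichlet characters with conductor in $(1,P]$, we may designate at most one as \emph{exceptional}, so that for every set $J\subseteq[1,3X]$ of $X$ consecutive integers,
$$\Big|\sum_{p\in J}\log p-X\Big|+\sum_\chi\Big|\sum_{p\in J}\chi(p)\log p\Big|\leq C_1X\exp\left(-c_1\frac{\log X}{\log P}\right).$$
Here $\chi$ runs over those of these characters that are not exceptional.
\end{theorem}

We fix $\delta$ so small that, for large $X$, this applies with $P=X^{3\delta}$ and the right side is at most $X/2$.

As in \cite{May16}, we avoid the exceptional character by removing one prime from the weights. Let $B_*$ be a prime factor of its conductor, if it exists. Call $B$ \emph{correct} if $B=B_*$ in the case that $B_*$ exists and is at most $w$, and if $B=1$ otherwise. The algorithm will guess the correct $B$. A larger $B_*$ is removed only in the analysis.

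Call a tuple \emph{clean} if it is valid and $q(\vec r)$ is not divisible by $B_*$. If $B_*$ does not exist, we ignore every condition that involves it. Let $A_*$ be the part of the sum $A$ that comes from clean tuples. We have $\Pr_{\vec r\sim\lambda}[B_*\,|\,q(\vec r)]\leq k/w$, so \eqref{eq-contract} gives
\begin{equation}\label{eq-close}
\|A_*\|\leq1,\qquad\|A-A_*\|\leq1/k.
\end{equation}

The value $A_*(N)$ depends only on the residues of $N$ modulo the primes $w<p\leq R$ other than $B_*$. Let $\E_i$ denote the average when these residues are independent, and each is uniform on $\Z_p\setminus\{-h_i\}$.

\begin{lemma}\label{lem-units}
For each $i$, we have $\E_i[A_*^2]\geq F^2/(4Z)$.
\end{lemma}
\begin{proof}
By symmetry take $i=k$. For distinct $j,l<k$, the definition of $v_{p,j}$ gives
\begin{equation}\label{eq-gram}
\E_k[v_{p,j}]=0,\qquad\E_k[v_{p,j}v_{p,l}]=\frac1{p-1},\qquad\E_k[v_{p,j}^2]=\frac{p-k+1}{p-1}\geq1-\frac kp.
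\end{equation}
On $\Z_p\setminus\{-h_k\}$ we also have the identity
\begin{equation}\label{eq-expand}
v_{p,k}=\frac{\sqrt{p-k}}{p-1}+\frac1{p-1}\sum_{j<k}v_{p,j}.
\end{equation}
Indeed, both sides equal $(p-k)^{-1/2}$ outside $\Omega_p$, and both vanish at $-h_j$ for $j<k$.

Substitute \eqref{eq-expand} into $A_*$. This gives $A_*=\sum_{\vec s}a_{\vec s}\,v_{\vec s}$, where $\vec s$ runs over $(k-1)$-tuples with squarefree product, and every contribution to $a_{\vec s}$ is nonnegative. Write $\eta(q)=\prod_{p|q}(1-k/p)$. The constant term of \eqref{eq-expand} is at least $p^{-1/2}(1-k/p)$. Keeping only the constant terms,
$$a_{\vec s}\geq\sum_{r:\,(\vec s,r)\text{ clean}}\sqrt{\lambda(\vec s)\lambda(r)}\,\frac{\eta(r)}{\sqrt r}=F\sqrt{\frac{\lambda(\vec s)}{Z}}\;\E_{r\sim\lambda'}\big[\eta(r)\one_{(\vec s,r)\text{ clean}}\big].$$
By \eqref{eq-gram} and independence, $\E_k[v_{\vec s}\,v_{\vec t}]\geq0$ for all $\vec s$ and $\vec t$, and $\E_k[v_{\vec s}^2]\geq\eta(q(\vec s))\geq\eta(q(\vec s))^2$. Dropping the cross terms and using Jensen's inequality,
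$$\E_k[A_*^2]\geq\sum_{\vec s}a_{\vec s}^2\,\eta(q(\vec s))^2\geq\frac{F^2}Z\Big(\E\big[\eta(q)\one_{(\vec s,r)\text{ clean}}\big]\Big)^2.$$
In the last expectation $s_1,\dots,s_{k-1}\sim\lambda$ and $r\sim\lambda'$ are independent, and $q$ is their product.

It remains to show that this expectation is at least $1/2$. Each factor of $q$ is divisible by $d$ with probability at most $1/d$, and has no prime divisor up to $w$. Hence
$$\E[1-\eta(q)]\leq\sum_{p>w}\frac{k^2}{p^2}\leq\frac1k,\qquad\Pr[q\text{ not squarefree}]\leq\sum_{p>w}\frac{k^2}{p^2}\leq\frac1k,\qquad\Pr[B_*\,|\,q]\leq\frac1{k^2}.$$
Since $r\leq R^{1/2}$, the event $q>R$ requires $q(\vec s)>R^{1/2}$. By Lemma \ref{lem-sums} and Markov's inequality, this has probability at most $1/4$. The expectation is therefore at least $3/4-3/k\geq1/2$.
\end{proof}

Now let $B$ be correct, and put $\mu_*(N)=A_*(N)^2/(5|I_B|)$ for $N\in I_B$.

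\begin{lemma}\label{lem-primes}
There is an absolute constant $c>0$ such that for each $i$,
$$\mu_*\big(\{N\in I_B:N+h_i\text{ is prime}\}\big)\geq\frac{2c\log k}k.$$
\end{lemma}
\begin{proof}
Consider the nonnegative function
$$\omega(y)=\one_{y\equiv\nu+h_i\ (\mathrm{mod}\ W)}\;A_*(y-h_i)^2.$$
It is periodic modulo $Q=W\prod_{w<p\leq R,\ p\neq B_*}p$. On the units modulo $Q$, expand it in Dirichlet characters as $\omega=\sum_\chi\omega_\chi\chi$. The coefficient $\omega_0$ of the principal character is the mean of $\omega$ over the units, so
$$\omega_0=\frac{\E_i[A_*^2]}{\varphi(W)}.$$
We note three facts about the other coefficients.
\begin{enumerate}
\item Since $\omega\geq0$, we have $|\omega_\chi|\leq\omega_0$ for every $\chi$.
\item Expanding the square writes $\omega$ as a sum of functions whose periods divide $Q$ and are at most $WR^2\leq X^{3\delta}$. So $\omega_\chi=0$ unless $\chi$ has conductor at most $X^{3\delta}$.
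\item Since $B$ is correct, $B_*$ does not divide $Q$. So no character modulo $Q$ is induced by the exceptional one.
\end{enumerate}
Every prime in $J=(X+h_i,2X+h_i]$ is a unit modulo $Q$, and distinct characters modulo $Q$ are induced by distinct primitive characters. Theorem \ref{thm-gal} therefore gives
$$\sum_{p\in J}\omega(p)\log p=\sum_\chi\omega_\chi\sum_{p\in J}\chi(p)\log p\geq\frac{\omega_0X}2.$$
Now use $|I_B|\leq2X/W$, Lemma \ref{lem-units}, and $\varphi(W)/W\leq2\rho$. The mass in the statement is at least
$$\frac W{10X}\cdot\frac{\omega_0X}{2\log3X}\geq\frac{F^2}{160\,\rho Z\log3X}.$$
By Lemma \ref{lem-sums} this is $\Omega((\log k)/k)$.
\end{proof}

\begin{theorem}[Algorithmic Maynard--Tao theorem]\label{thm-clusters}
There are absolute constants $c,k_0>0$ and a quantum algorithm with the following property. Given $X$ and an admissible tuple $h_1,\dots,h_k\in[0,k^3]$ with $k_0\leq k\leq n^{1/5}$, it finds in expected time $\poly(n)$ an $N\in(X,2X]$ such that at least $c\log k$ of the numbers $N+h_i$ are prime.
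\end{theorem}
\begin{proof}
Take $c$ from Lemma \ref{lem-primes}, and enlarge $k_0$ so that $c\log k_0\geq4$. A trial chooses $B$ uniformly from $1$ and the primes up to $w$, samples $N$ by Theorem \ref{thm-mt}, and tests each $N+h_i$ for primality.

Suppose $B$ is correct, and let $S$ be the set of $N\in I_B$ that give at least $c\log k$ primes. By Theorem \ref{thm-ls} and \eqref{eq-close}, $\mu_*$ has total mass at most $1$. Summing Lemma \ref{lem-primes} over $i$ gives
$$2c\log k\leq c\log k+k\,\mu_*(S),$$
and so $\mu_*(S)\geq4/k$.

The trial outputs $N$ with probability $\mu(N)=A(N)^2/(5|I_B|)$. By the triangle inequality, Theorem \ref{thm-ls} and \eqref{eq-close},
$$\sqrt{\mu(S)}\geq\sqrt{\mu_*(S)}-\|A-A_*\|\geq\frac2{\sqrt k}-\frac1k\geq\frac1{\sqrt k}.$$
The guess $B$ is correct with probability at least $k^{-3}$. So each trial succeeds with probability at least $k^{-4}\geq1/n$.
\end{proof}

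\begin{corollary}
For large $X$ and every $1\leq m\leq(c/6)\log n$, a quantum computer can find, in expected time $\poly(n)$, an interval of length $e^{O(m)}$ that starts in $(X,2X]$ and contains at least $m$ primes.
\end{corollary}
\begin{proof}
Let $k=\max(k_0,\lceil e^{m/c}\rceil)$, so that $k\leq n^{1/5}$. The first $k$ primes greater than $k$ form an admissible tuple in $[0,k^2]$. Apply Theorem \ref{thm-clusters}.
\end{proof}

\section{Putting the Pieces Together}\label{sec-summary}

On a quantum computer, the size of a progression or cluster of primes need not appear in the exponent of the running time. For the general sieve problem we also know the classical answer in the oracle model: there the dependence on $k$ in the exponent cannot be avoided.

We expect the classical difficulty to persist without an oracle. For a concrete case, take $z=n^2$ and $k=\lfloor n/(6\log n)\rfloor$. The whole instance can then be written down in $\poly(n)$ bits, and a solution can be checked by division. Theorem \ref{thm-sieve} finds one in polynomial time, while on a random instance the wheel needs $2^{\Theta(n/\log n)}$ trials.

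\begin{conjecture}
For these parameters, no classical polynomial-time algorithm finds a sifted integer in $\{1,\dots,X\}$ for a random instance with constant probability.
\end{conjecture}

\begin{conjecture}
There is no function $f$ for which a classical algorithm finds a $k$-term arithmetic progression of primes in $(X,2X]$ in expected time $f(k)\cdot\poly(n)$, for all $k$ and all $X\geq X_0(k)$.
\end{conjecture}

Either conjecture implies $\mathbf{NP}\not\subseteq\mathbf{BPP}$, so a realistic aim is to derive one of them from a standard assumption. Our evidence for them is Corollary \ref{cor-classical} and the behavior of the known searches. It would also be interesting to find the best quantum dependence on $k$ in Theorem \ref{thm-ap}, which we have not tried to optimize.

\begin{thebibliography}{BBBV97}
\small
\bibitem[AKS04]{AKS04} M. Agrawal, N. Kayal, and N. Saxena. PRIMES is in P. \emph{Ann. of Math.} 160, 2004.
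\bibitem[AT03]{AT03} D. Aharonov and A. Ta-Shma. Adiabatic quantum state generation and statistical zero knowledge. \emph{STOC}, 2003.
\bibitem[BBBV97]{BBBV97} C. H. Bennett, E. Bernstein, G. Brassard, and U. Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.} 26, 1997.
\bibitem[CLZ22]{CLZ22} Y. Chen, Q. Liu, and M. Zhandry. Quantum algorithms for variants of average-case lattice problems via filtering. \emph{EUROCRYPT}, 2022.
\bibitem[FU16]{FU16} B. Fefferman and C. Umans. On the power of quantum Fourier sampling. \emph{TQC}, 2016. Numbering refers to the arXiv version of July 2015.
\bibitem[Gal70]{Gal70} P. X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.} 11, 1970.
\bibitem[GRS00]{GRS00} O. Goldreich, D. Ron, and M. Sudan. Chinese remaindering with errors. \emph{IEEE Trans. Inform. Theory} 46, 2000.
\bibitem[GT08]{GT08} B. Green and T. Tao. The primes contain arbitrarily long arithmetic progressions. \emph{Ann. of Math.} 167, 2008.
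\bibitem[GT10]{GT10} B. Green and T. Tao. Linear equations in primes. \emph{Ann. of Math.} 171, 2010.
\bibitem[GT12]{GT12} B. Green and T. Tao. The M\"obius function is strongly orthogonal to nilsequences. \emph{Ann. of Math.} 175, 2012.
\bibitem[GTZ12]{GTZ12} B. Green, T. Tao, and T. Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.} 176, 2012.
\bibitem[JSW$^+$25]{JSW25} S. P. Jordan, N. Shutty, M. Wootters, A. Zalcman, A. Schmidhuber, R. King, S. V. Isakov, T. Khattar, and R. Babbush. Optimization by decoded quantum interferometry. \emph{Nature}, 2025. arXiv:2408.08292.
\bibitem[KGJ$^+$26]{KGJ26} M. J. Kramer, E. Gil-Fuster, B. D. M. Jones, J. Eisert, and F. J. Schreiber. A provable quantum advantage for approximate optimization via decoded quantum interferometry. arXiv:2610.02145, 2026.
\bibitem[Kit95]{Kit95} A. Kitaev. Quantum measurements and the Abelian stabilizer problem. arXiv:quant-ph/9511026, 1995.
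\bibitem[Kob73]{Kob73} I. Kobayashi. A note on the Selberg sieve and the large sieve. \emph{Proc. Japan Acad.} 49, 1973.
\bibitem[LS14]{LS14} J. I. Latorre and G. Sierra. Quantum computation of prime number functions. \emph{Quantum Inf. Comput.} 14, 2014. arXiv:1302.6245.
\bibitem[May15]{May15} J. Maynard. Small gaps between primes. \emph{Ann. of Math.} 181, 2015.
\bibitem[May16]{May16} J. Maynard. Dense clusters of primes in subsets. \emph{Compos. Math.} 152, 2016. arXiv:1405.2593.
\bibitem[MN26]{MN26} R. Mazumder and P. Niroula. Discovering new problems for decoded quantum interferometry. arXiv:2610.06753, 2026.
\bibitem[MT10]{MT10} R. A. Moser and G. Tardos. A constructive proof of the general Lov\'asz Local Lemma. \emph{J. ACM} 57, 2010.
\bibitem[MV74]{MV74} H. L. Montgomery and R. C. Vaughan. Hilbert's inequality. \emph{J. London Math. Soc.} (2) 8, 1974.
\bibitem[MV75]{MV75} H. L. Montgomery and R. C. Vaughan. The exceptional set in Goldbach's problem. \emph{Acta Arith.} 27, 1975.
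\bibitem[Reg09]{Reg09} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM} 56, 2009.
\bibitem[RS62]{RS62} J. B. Rosser and L. Schoenfeld. Approximate formulas for some functions of prime numbers. \emph{Illinois J. Math.} 6, 1962.
\bibitem[Sel91]{Sel91} A. Selberg. Lectures on sieves. In \emph{Collected Papers}, Vol. II. Springer, 1991.
\bibitem[Sho97]{Sho97} P. W. Shor. Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer. \emph{SIAM J. Comput.} 26, 1997.
\bibitem[SW20]{SW20} J. P. Sorenson and J. Webster. Two algorithms to find primes in patterns. \emph{Math. Comp.} 89, 2020. arXiv:1807.08777.
\bibitem[YZ24]{YZ24} T. Yamakawa and M. Zhandry. Verifiable quantum advantage without structure. \emph{J. ACM} 71, 2024.
\bibitem[Zha14]{Zha14} Y. Zhang. Bounded gaps between primes. \emph{Ann. of Math.} 179, 2014.
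\end{thebibliography}

\appendix

\section{Computation of the Normalizing Sums}\label{app-sums}

Here we prove Lemma \ref{lem-sums}. Mertens' theorem gives $\rho=\Omega(1/\log k)$. Since $n\geq k^5$, we have $L\geq\delta k^4/(C_0\log k)$, while $\log W_0\leq2k^3$. So once $k_0$ is large in terms of $\delta$ and $C_0$,
$$1+\log W_0\leq\rho L\leq L.$$

Let $a\in\{1,2\}$. The range $(2^iW_0,2^{i+1}W_0]$ contains exactly $\rho2^iW_0$ integers coprime to $W_0$, so their reciprocals sum to between $\rho/2$ and $\rho$. On this range $x=\log r$ runs over an interval of length $\log2$, on which $(L+x)^{-a}$ varies by a factor of at most $4$. So the sum of $\psi(r)^a/r$ over these integers is within absolute constant factors of $\rho\int(L+x)^{-a}\,dx$, taken over that interval.

The ranges contained in $[1,e^{kL}]$ cover $L\leq x\leq kL-1$. The ranges that meet $[1,e^{kL}]$ lie within $0\leq x\leq kL+1$. Over either interval the integral is $\Theta(\log k)$ for $a=1$, and $\Theta(1/L)$ for $a=2$. The remaining terms, with $r\leq W_0$, contribute at most $(1+\log W_0)L^{-a}\leq\rho L^{1-a}$. Therefore
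$$F=\Theta(\rho\log k),\qquad Z=\Theta(\rho/L),$$
with implied constants that do not depend on $\delta$ or $C_0$.

Since $\psi(r)^2(L+\log r)=\psi(r)$, there is an absolute constant $C_2$, also independent of $C_0$, with
$$\E_{r\sim\lambda}[\log r]\leq\frac FZ\leq C_2L\log k=\frac{C_2\log R}{C_0k}.$$
We set $C_0=8C_2$, which gives the first claim. For the second,
$$\frac{F^2}Z=\Theta(\rho L\log^2k)=\Theta\left(\frac{\delta}{C_0}\cdot\frac{\rho n\log k}{k}\right).$$

\section{A Small Example of the Selberg Amplitude}

Take $k=1$, $z=3$ and $\Omega_2=\Omega_3=\{0\}$, so that the sifted integers are those coprime to $6$. Then $V=1/3$, $\gamma_2=1$ and $\gamma_3=1/2$. The random integer $\bq$ takes the values $1,2,3,6$ with probabilities $\frac13,\frac13,\frac16,\frac16$. With $R=3$ we discard only $q=6$, and
$$\sqrt3\,A_3(N)=1-e(N/2)-\tfrac12e(N/3)-\tfrac12e(2N/3).$$
Its values are:
$$\begin{array}{c|cccccc}
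N\bmod6&0&1&2&3&4&5\\\hline
\sqrt3\,A_3(N)&-1&5/2&1/2&1&1/2&5/2
\end{array}$$
The squares sum to $15$, so $\|A_3\|^2=15/18=G_3$, in agreement with \eqref{eq-value}. The two sifted classes make up one third of the integers and carry five sixths of the weight.

\end{document}
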